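# The wet honeycomb theorem, and Caroccia's conjecture on sums of Cheeger constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least mean perimeter of a planar packing by regions of equal area at every prescribed density, with no assumption on the shape of the regions. The optimum is the honeycomb with rounded corners. This was known for convex regions (Fejes Tóth and Heppes) and at density one (Hales). The same method proves Caroccia's conjecture that the honeycomb asymptotically minimizes the sum of the Cheeger constants of $N$ disjoint cells.

## 1. Results

A *cell* is a set $E$ of positive area $|E|$ and finite perimeter $P(E)$. It need not be convex or connected. A *packing* is a family of cells that are disjoint up to null sets. Put
$$\gamma=2\sqrt3-\pi=0.32250\ldots$$

How small can the mean perimeter of a packing by unit-area cells be, if its density is $\delta$? This is the ground state problem for a two-dimensional foam with liquid fraction $1-\delta$. For $\delta\le\pi/\sqrt{12}$ one can use discs. By Thue's theorem this is impossible for larger $\delta$.

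The natural candidate is then the *wet honeycomb*, obtained from the regular hexagonal tiling by rounding all corners with circular arcs of a common radius. Its unit-area cells have perimeter
$$\mathcal P(\delta)=\frac{2}{\sqrt\delta}\Big(\sqrt[4]{12}-\sqrt{\gamma(1-\delta)}\Big).$$

**Previous results.** L. Fejes Tóth and Heppes [8] proved that this value is optimal among packings of *convex* cells; see also [7, §26]. Hales [9] removed convexity for $\delta=1$, which is the honeycomb theorem. To my knowledge, the problem for arbitrary cells was open at every intermediate density.

**Theorem 1.** *Let $\pi/\sqrt{12}<\delta\le1$.*

*(a) If $N$ unit-area cells are packed in a bounded set $K$ of finite perimeter and area $N/\delta$, then*
$$\sum_i P(E_i)\ge N\,\mathcal P(\delta)-P(K).$$

*(b) Every doubly periodic packing of density $\delta$ by bounded unit-area cells has mean perimeter at least $\mathcal P(\delta)$. For $\delta<1$, equality holds only for the wet honeycomb.*

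Applying (a) to large discs gives the sharp bound for every packing of the plane of density $\delta$ by unit-area cells of uniformly bounded diameter. By (b), the term $P(K)$ can be dropped when congruent copies of $K$ tile the plane periodically. This covers all triangles and quadrilaterals, and the regular hexagon. We do not claim that it can be dropped for other containers.

Our second result concerns
$$H_N(\Omega)=\inf\Big\{\sum_{i=1}^N\frac{P(E_i)}{|E_i|}:\ (E_i)\text{ a packing in }\Omega\Big\},$$
the least sum of the Cheeger constants of $N$ disjoint subsets of $\Omega$.

Caroccia [6] showed that $|\Omega|^{1/2}N^{-3/2}H_N(\Omega)$ lies asymptotically between $2\sqrt\pi$ and $\sqrt\pi+\sqrt[4]{12}$, and conjectured that the upper value is the limit. This was proved for convex cells in [5]. For arbitrary cells, Bucur and Fragalà [4] proved the weaker statement in which the mean of the Cheeger constants is replaced by their maximum.

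**Theorem 2.** *For every nonempty bounded open set $\Omega\subset\mathbb R^2$,*
$$\lim_{N\to\infty}|\Omega|^{1/2}N^{-3/2}H_N(\Omega)=\sqrt\pi+\sqrt[4]{12}.$$

**Method.** The key idea comes from [4]. One passes to an optimal configuration, applies an isoperimetric inequality to the *inner parallel curve* of each cell, and estimates the empty space separately.

In [4] all corner radii can be replaced by the smallest one, which is not possible for a sum. In Theorem 1, moreover, the area inside the parallel curve is not determined by the radius. We therefore prove two new tools: a void estimate for unequal radii (Lemma 5), and an interpolation between the circular and polygonal isoperimetric inequalities (Lemma 6).

From Hales [9] we borrow the truncated area, the merging of neighbouring cells, and the bookkeeping of areas between arcs and chords. We do not use his hexagonal inequality. All numerical steps are evaluations of explicit constants.

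## 2. Minimal packings of a torus

We use the constants
$$k=\frac{2\pi}9-\frac1{\sqrt3}=0.12078\ldots,\qquad \mu=\sqrt{2\sqrt3/\pi}=1.05007\ldots,$$
$$Q=(\sqrt\pi+\sqrt[4]{12})^2=2\pi+2\pi\mu+\gamma=13.2035\ldots$$
Note that $\gamma=\pi/3-6k$.

Fix $\rho\in(0,1)$ and put $d=1-\rho$. The regular hexagon of inradius 1, with corners rounded at radius $\rho$, has area and perimeter
$$A_0=2\sqrt3-\gamma\rho^2=\pi+\gamma d(2-d),\qquad P_0=2\pi+2\gamma d .$$
Set
$$\Pi=d/\rho,\qquad e=P_0+\Pi\gamma\rho^2=2A_0-\gamma\rho d=\pi+A_0+\gamma d,$$
$$\phi(A)=e\min(A/A_0,1).$$
Then $\pi<A_0<2\sqrt3$, $\ 1.97<e/A_0<2$, and $e<6.93$.

Let $T$ be a flat torus whose closed geodesics have length at least 100. For a finite packing of $T$, write $A_i=|E_i|$, $P_i=P(E_i)$ and $h_i=P_i/A_i$, and let $V$ be the uncovered set.

**Proposition 3.** *Every finite packing of $T$ satisfies*
$$\sum P_i+\Pi|V|\ge\sum\phi(A_i)-14,\tag{W}$$
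$$|T|\ge Q\sum(3-2h_i)-80.\tag{C}$$

To prove this, we minimize $\sum\Phi(E_i)$ over all finite packings, with the number of cells free. We take

- for (W): $\Phi=P-\Pi A-\phi(A)$ and $\Lambda=\Pi+e/A_0$;
- for (C): $\Phi=2P/A-3$ and $\Lambda=3/2$.

It suffices to prove each inequality for one minimizer. Both are trivial for packings with at most two cells.

The regularity argument below follows Caroccia [6]; compare [3, 11]. Curvature is counted positive where a cell is convex.

**Lemma 4.** *Each problem has a minimizer whose cells are connected open sets with $C^1$ boundary and satisfy $P_i\le\Lambda A_i$. If it has at least three cells, the following hold.*

*(i) There are numbers $\sigma_i,p_i>0$ such that $\partial E_i$ consists of finitely many arcs of two kinds:*

- *free arcs, which border $V$ and have radius $r_i=\sigma_i/p_i$;*
- *junction arcs, which are the components of the sets $\partial E_i\cap\partial E_j$, may be single points, and have curvature $(p_i-p_j)/(\sigma_i+\sigma_j)<1/r_i$.*

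*No point lies on three boundaries. In (W), $\sigma_i=1$ and $\Pi\le p_i\le\Lambda$, with $p_i=\Lambda$ if $A_i<A_0$. In (C), $r_i=1/h_i\ge2/3$.*

*(ii) Each cell is a topological disc, or an annulus with $P_i\ge200$, except for at most one cell, which is the complement of a disc. Closed junction curves are geodesics. In particular, every disc cell has a free arc.*

*(iii) In (W), every junction arc of $E_i$ has length at most $\min(A_i,A_0)$.*

*Proof. Existence.* Cells with $\Phi>0$ can be discarded, so we may assume $P_i\le\Lambda A_i$. The isoperimetric inequality on $T$ then bounds the areas from below, and hence bounds the number of cells. Compactness in $BV$ gives a minimizer.

*Regularity.* In both problems, minimality gives
$$P(E_i)\le P(F)+\Lambda|E_i\triangle F|\tag{1}$$
whenever $F$ is disjoint from the other cells.

Now let $F$ be any set that differs from $E_i$ only in a small ball. For $j\ne i$, apply (1) to $E_j$ and $E_j\setminus F$, and use
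$$P(F\setminus E_j)+P(E_j\setminus F)\le P(F)+P(E_j).$$
This gives $P(F\setminus E_j)\le P(F)+\Lambda|F\cap E_j|$. Removing the other cells from $F$ one at a time, we see that (1) holds for this $F$ too.

A planar set with this property is equivalent to an open set with $C^1$ boundary [10, Theorems 21.8 and 28.1]. Three disjoint such sets cannot share a boundary point, since each has density $1/2$ there.

Splitting cells into their components does not increase the energy. In (W) this is because $\phi$ is subadditive. In (C), minimality forces all components of a cell to have the same ratio $P/A$, and $\Phi\le0$.

*(i)* Denote by a dot the derivative along the flow of a smooth vector field. We claim that $\sum\sigma_i\dot P_i=\sum p_i\dot A_i$ for all such fields. In (C), take $\sigma_i=1/A_i$ and $p_i=P_i/A_i^2$. In (W), let $I$ be the product of the superdifferentials of $\Pi A+\phi(A)$ at the points $A_i$. Minimality gives $\sum\dot P_i\le\max_{p\in I}\sum p_i\dot A_i$, and the Hahn–Banach theorem provides the required $p\in I$. The curvature formulas follow.

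Near a contact point, the two boundaries are graphs $f_1\le f_2$, and $f_2-f_1$ is strictly convex wherever it is positive. Its zero set is therefore an interval. By compactness there are finitely many arcs.

*(ii)* Suppose a boundary curve of $E_i$ bounds a closed disc $D$ disjoint from $E_i$, and that $E_i$ has another boundary curve. Translate $D$ and its contents inside $E_i\cup D$ until the first contact. This either lowers the energy, or produces a minimizer in which a cell has density zero at a boundary point. Both are impossible.

Hence a cell with a contractible boundary curve is a disc or the complement of a disc, and at most one cell is of the second kind. Every other cell is an annulus bounded by two noncontractible curves. A contractible closed junction curve would force the packing to have exactly two cells. A noncontractible closed curve of constant curvature is a geodesic.

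*(iii)* Merging $E_i$ with a neighbour across an arc of length $l$ saves at least $2l$ in perimeter and loses at most $\phi(A_i)\le2\min(A_i,A_0)$. ∎

In Sections 3–6 we fix such a minimizer with at least three cells. For the cell $E_i$, let

- $\chi_i$ be its Euler characteristic;
- $n_i$ be the number of its free arcs, and $\omega_i$ their total angle;
- $\Theta_i$ be the total signed curvature of its junction arcs.

For a junction arc of $E_i$ of length $l$, let $x$ be the signed area between a lift of the arc and its chord. It has the sign of the curvature, and is $0$ for geodesics. Dido's inequality gives $|x|\le l^2/2\pi$. Let $X_i$ be the sum of these areas over the junction arcs of $E_i$.

The two sides of an arc contribute with opposite signs. Together with Gauss–Bonnet, this gives
$$\sum X_i=0,\qquad\sum\Theta_i=0,\qquad\omega_i=2\pi\chi_i-\Theta_i.\tag{2}$$

## 3. The voids

**Lemma 5.** *Suppose that $c\ge0$, $c_i\le c$, and $r_i^2(\tan t-t)\ge\xi_it-c_i$ for all $t\in(0,\pi/2)$. Then*
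$$|V|\ge\sum_i\Big[\Big(\frac{\xi_i}2-\frac{3c}\pi\Big)\omega_i+(c-c_i)n_i\Big].$$

*Proof.* We may assume that there are free arcs.

*An auxiliary surface.* Take the completion of the open set $T\setminus\bigcup\overline{E_i}$ in its path metric. Along each free arc $\alpha$, of radius $r_\alpha$ and angle $\omega_\alpha$, attach an abstract circular sector of that radius and angle. At each cusp of $V$, two bounding radii join to form a straight segment. The result is a flat surface with geodesic boundary, with corners only at the apices of the sectors.

Double this surface along its boundary. We obtain a closed flat cone surface $\Sigma$, possibly disconnected, and we mark the apices. Each arc $\alpha$ yields a disc of radius $r_\alpha$ and cone angle $2\omega_\alpha$ about a marked point. If $\alpha$ is a whole circle without contacts, we attach a full disc instead, and it yields two ordinary discs. The open discs are disjoint, and their complement has area $2|V|$.

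*Its power diagram* (compare [2]). Define
$$f(z)=\min_O\big(\operatorname{dist}(z,O)^2-r_O^2\big),$$
where $O$ runs over the marked points. Call a shortest path from $O$ to $z$ *realizing* if $O$ attains the minimum. Such a path cannot pass through another marked point $O'$, because $\operatorname{dist}(O,O')>r_O$ would make $O'$ strictly better. So it is a straight segment.

At an unmarked point $z$, the realizing segments arrive in distinct directions. They form a compact and discrete set, hence a finite one. Those for nearby points are perturbations of them. Thus, in a flat chart around $z$, the function $f-|\cdot|^2$ is the minimum of finitely many distinct affine functions that agree at $z$.

It follows that the set $\mathcal G$ of points with more than one realizing segment is a finite geodesic graph. Its vertices have degree at least 3, and the angles at its vertices are less than $\pi$. It misses the open discs.

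Along a realizing segment from $O$, with arclength $t$, the function $f-t^2$ is concave. It is at most $-r_O^2$ and equals $-r_O^2$ at both ends, so it is constant. A concave function that is affine on a segment has the same superdifferential at all interior points of the segment. Apply this to $f-|\cdot|^2$ in a chart developed along the segment. Since the segment misses $\mathcal G$ near $O$, its whole interior misses $\mathcal G$.

Therefore each face of $\mathcal G$ is an open topological disc, star-shaped about exactly one marked point $O$. It is a fan of triangles with apex $O$ whose bases are edges of $\mathcal G$.

The face is locally convex. So its boundary stays on the inner side of the line of any base, throughout the acute angle between that base and the perpendicular from $O$ to the line. As the face contains the open disc about $O$, this line has distance at least $r_O$ from $O$. A triangle with apex angle $2t$ therefore has area at least $r_O^2\tan t$.

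*Counting.* Let $N_\alpha$ be the number of triangles belonging to $\alpha$. Their half-angles $t$ sum to $\omega_\alpha$. Writing $i$ for the index of the cell of $\alpha$, we get
$$2|V|\ge\sum_\alpha(\xi_i\omega_\alpha-c_iN_\alpha).\tag{3}$$

We have $N_\alpha\ge2$. Indeed, the two ends of $\alpha$ give two boundary points of the face at distance exactly $r_\alpha$ from the apex, and each base contains at most one such point. For a whole circle the claim is clear.

Let $\mathcal G$ have $\mathsf E$ edges and $\mathsf F$ faces. Euler's formula and the degree bound give $\mathsf E\le3(\mathsf F-\chi(\Sigma))$. Gauss–Bonnet gives $2\pi(\mathsf F-\chi(\Sigma))=2\sum\omega_\alpha$. Hence
$$\sum N_\alpha=2\mathsf E\le\frac6\pi\sum\omega_\alpha .$$
Add the nonpositive quantity $c\sum(N_\alpha-6\omega_\alpha/\pi)$ to the right side of (3), and use $N_\alpha\ge2$. ∎

## 4. The inner parallel curve

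Consider a disc cell, lift it to the plane, and drop the index. As in [4], move each boundary point a distance $r$ along the inner normal. The free arcs collapse to points. A junction arc of curvature $\kappa$ is scaled by $1-r\kappa>0$.

We obtain a closed curve $\Gamma$ made of $n$ arcs, which may be degenerate and may cross. By Steiner's formulas, its length and signed area are
$$L=P-2\pi r,\qquad a=A-rP+\pi r^2.\tag{4}$$
Since $x$ has the sign of $\kappa$, the total signed area between the arcs of $\Gamma$ and their chords satisfies
$$X'=\sum(1-r\kappa)^2x\le X.\tag{5}$$

Put $\eta_1=\eta_2=0$ and $\eta_n=\frac{\pi}{n\tan(\pi/n)}$ for $n\ge3$. To five decimals,
$$\eta_3,\dots,\eta_9=.60460,\ .78540,\ .86481,\ .90690,\ .93194,\ .94806,\ .95905.$$
We use two classical inequalities, both valid in the presence of self-intersections. A closed curve of length $L$ has signed area at most $L^2/4\pi$. A closed polygon of length $L$ with at most $n$ sides has signed area at most $\eta_nL^2/4\pi$.

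**Lemma 6.** *Let $\lambda=1+\varepsilon\in[0,2]$, $\ \eta_n\le\eta<1$ and $0<y\le1$. If $y(y-\eta)\ge\varepsilon^2(1-\eta)$, then*
$$a-\lambda X\le y\,\frac{L^2}{4\pi}.\tag{6}$$
*Consequently (6) holds for each of the following values of $y$:*

1. *$y=1$;*
2. *$y=\eta+\varepsilon^2(1-\eta)/\eta$, if $\eta>0$;*
3. *any $y\ge|\varepsilon|$, if $n\le2$;*
4. *$y=3/4$, if $n=3$ and $|\varepsilon|\le1/2$.*

*Proof.* Put $s=-\varepsilon/y$. The hypothesis reads
$$s^2(1-\eta)\le1-\eta/y,\tag{7}$$
so $|s|\le1$. The polygon formed by the chords of $\Gamma$ has signed area $a_c=a-X'$. Let $L_c$ be its length.

For $s\ne0$, stretch each arc by the factor $1/s$ perpendicular to its chord. The new closed curve has signed area $a_c+X'/s$. Call its length $L_s$.

If $(v_1,v_2)$ are the components of the velocity of $\Gamma$ along and across the current chord, then the vector
$$\Big(\sqrt{s^2v_1^2+v_2^2},\ \sqrt{1-s^2}\,|v_1|\Big)$$
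has norm $|v|$. Integrating and using the triangle inequality gives $L^2\ge s^2L_s^2+(1-s^2)L_c^2$. The isoperimetric inequality for the stretched curve now yields
$$\frac{L^2}{4\pi}\ge s^2a_c+sX'+(1-s^2)\frac{L_c^2}{4\pi}.$$
This also holds for $s=0$.

The last term is at least $(1/y-s^2)a_c$. This is trivial if $a_c\le0$. Otherwise it follows from $a_c\le\eta L_c^2/4\pi$ and (7). Thus
$$\frac{L^2}{4\pi}\ge\frac{a_c}y+sX'=\frac{a-\lambda X'}y,$$
and (5) gives (6). The four special cases follow by substitution, using that (6) persists under increasing $y$ and under limits. ∎

## 5. Proof of (W)

Put
$$\beta=d(1+d/8),\qquad w_i=\min(\Pi r_i^2,\beta).$$
The tangent line at $\pi/6$ gives $\tan t-t\ge t/3-k$. So Lemma 5 applies with $\xi_i=w_i/(3\Pi)$, $c_i=kw_i/\Pi$ and $c=k\beta/\Pi$.

The weight $w_i$ is a nonincreasing function of $p_i$, and junction arcs have curvature $(p_i-p_j)/2$. Hence $\sum w_i\Theta_i\le0$. Using (2), we obtain
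$$\sum P_i+\Pi|V|\ge\sum G_i,\tag{8}$$
where
$$G_i=P_i+X_i+\Big(\frac\pi3w_i-6k\beta\Big)\chi_i+k(\beta-w_i)n_i.$$

By Lemma 4(iii), each junction arc satisfies $|x|\le\sqrt3\,l/\pi$ and $|x|\le6/\pi$. Therefore
$$P+X\ge0.448P,\qquad P+X\ge P-6n/\pi.\tag{9}$$
An annulus thus has $G\ge89>\phi(A)$. The exceptional cell has $G\ge-\beta\gamma\ge\phi(A)-14$. So (W) follows from the next lemma.

**Lemma 7.** *Every disc cell satisfies $G\ge\phi(A)$. Equality forces $n=6$, $r=\rho$, $A=A_0$ and $P=P_0$.*

*Proof.* Write $u=P/2\pi$, $m=n-6$ and $g=\gamma-km$. Then
$$G=P+X+wg+k\beta m .$$
We have $g>0$ exactly when $n\le8$. If $n\ge9$ or $w=\beta$, then $wg+k\beta m\ge\beta\gamma$. So in all cases
$$G\ge P+X-k\beta(6-n)_+,\qquad k\beta<0.136.\tag{10}$$
By (4), inequality (6) becomes
$$\lambda X\ge A-\pi u^2+\pi(1-y)(u-r)^2.\tag{11}$$
We shall use that, for $\lambda\ge0.6$, the function $A/\lambda-\phi(A)$ has its unique minimum at $A=A_0$.

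**Case 1: $u\le0.8$.** Taking $\lambda=1/2$ and $y=1$ gives $P+X-\phi(A)\ge2\pi u(1-u)>0$. This suffices if $n\ge6$.

Suppose $n\le5$. Since $A\le\pi u^2<A_0$, we have $p=\Lambda$. Thus $r\le A/P\le u/2$, and all junction arcs of the cell have $\kappa\ge0$. By Lemma 4(iii),
$$\pi u\le2\pi(u-r)=L\le nA\le n\pi u^2.$$
So $u\ge0.2$, and $2\pi u(1-u)>1>5k\beta$.

**Case 2: $u\ge2$.** If $n\le2$, then (9) gives $P+X>8.7>e+5k\beta$.

If $n\ge3$, it suffices by (10) to show $P+X-\phi(A)>0.41$. For $u\ge2.63$ this follows from $0.448P>7.4$. For $2\le u\le2.63$, take $\lambda=2$ and $y=1$ to get
$$P+X-\phi(A)\ge2\pi-\frac\pi2(u-2)^2-\frac32A_0>0.46 .$$

From now on $0.8\le u\le2$. Taking $\lambda=u$ and $y=1$ gives
$$P+X-\phi(A)\ge\pi u+A_0/u-e.\tag{12}$$

**Case 3: $n\ge9$ or $w=\beta$.** We have
$$2\sqrt{\pi A_0}=\pi+A_0-(\sqrt{A_0}-\sqrt\pi)^2\ge\pi+A_0-\gamma^2d^2/\pi.$$
So (12) gives
$$G-\phi(A)\ge2\sqrt{\pi A_0}-e+\beta\gamma\ge\gamma d^2\Big(\frac18-\frac\gamma\pi\Big)>0 .$$

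In the remaining cases $n\le8$ and $w=\Pi r^2$. Put
$$b=dg\in(0,0.93),\qquad\lambda=1+\varepsilon=\frac{\pi u}{\pi+b}>0.6 .$$

**Case 4: $\lambda\ge3/2$.** The right side of (12) is at least $\pi u+2\sqrt3/u-4\sqrt3$. This function is convex in $u$. At $u=3/2$ it is positive and its slope exceeds $1.6$. Since $u\ge\frac32(1+b/\pi)$, its value exceeds $0.76b$.

For $0\le j\le5$ we have $0.76(\gamma+kj)\ge\frac98kj$. Hence $0.76b\ge k\beta(6-n)_+$, and (10) gives $G>\phi(A)$.

**Case 5: $|\varepsilon|\le1/2$.** Put $z=u-r$. Then
$$wg=br^2/\rho\ge2br-b\rho=2bu-2bz-b\rho,$$
with equality only if $r=\rho$. Insert this and (11), with $y<1$, into $G$. Minimize the resulting quadratic in $z$, and substitute $u=\lambda(\pi+b)/\pi$. This gives
$$G\ge\lambda\Big(\pi+2b-\frac{d^2g^2y}{\pi(1-y)}\Big)+\frac A\lambda-b\rho+k\beta m.\tag{13}$$

Choose $y=1/2$ for $n\le2$ and $y=3/4$ for $n=3$. For $n\ge4$ use choice 2 of Lemma 6 with $\eta=\eta_n$, for which
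$$\frac y{1-y}\le\frac{\eta_n}{1-\eta_n}+\frac{\varepsilon^2}{(1-\eta_n)(\eta_n-1/4)} .$$
In every case $\dfrac{g^2y}{\pi(1-y)}\le Y+Z\varepsilon^2$, with $Y$ and $Z$ as in the table. Its last two rows involve
$$S=\gamma-Y-\tfrac78km,\qquad D=2-\tfrac32Z.$$

| $n$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|
| $Y$ | .45 | .45 | .45 | .371 | .401 | $\gamma$ | .178 | .039 |
| $Z$ | 0 | 0 | 0 | .9 | .8 | .6 | .3 | .1 |
| $S\ge$ | .40 | .29 | .18 | .16 | .027 | 0 | .038 | .072 |
| $k^2m^2/D\le$ | .19 | .12 | .07 | .09 | .019 | 0 | .010 | .032 |

Let $B=\pi+2b-d^2Y$, so that $B-A_0=-2kdm-d^2(Y-\gamma)$. The table shows that $m(Y-\gamma)\le0$ and $|Y-\gamma|\le4k|m|$. Hence $|B-A_0|\le2kd|m|$.

Subtract $\phi(A)$ from (13) and replace $A$ by the minimizing value $A_0$. Use $e=2A_0-\gamma\rho d$ and the identity
$$\lambda B+A_0/\lambda=2A_0+(1+\varepsilon)(B-A_0)+A_0\varepsilon^2/\lambda .$$
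We find
$$\begin{aligned}
G-\phi(A)&\ge d^2S+(B-A_0)\varepsilon+(A_0/\lambda-\lambda d^2Z)\varepsilon^2\\
&\ge d^2S-2kd|m||\varepsilon|+D\varepsilon^2\\
&\ge d^2\big(S-k^2m^2/D\big).
\end{aligned}$$
This is positive for $n\ne6$. For $n=6$ the middle line equals $D\varepsilon^2$. Equality then requires $\varepsilon=0$, that is $P=P_0$, together with $r=\rho$ and $A=A_0$. ∎

## 6. Proof of (C)

Now $r=1/h\ge2/3$ for every cell. The function
$$\psi(h)=\max_{0<t<\pi/2}\big[t/3-h^{-2}(\tan t-t)\big]$$
has its maximizer at $\tan t=h/\sqrt3$, so
$$\psi'(h)=\frac2{3\sqrt3}\int_0^1\frac{s^2\,ds}{1+h^2s^2/3}.$$
Thus $\psi$ is concave, with $\psi(1)=k$ and $\psi'(1)=\gamma/3$. Lemma 5 therefore applies with $\xi_i=1/3$, $c_i=k+\gamma(h_i-1)/3$ and $c=2k$.

Let $\widehat X$ be defined like $X$, but with each $x$ truncated to $[-1,1]$. Then $\sum\widehat X_i=0$. By (2) and Lemma 5,
$$|T|+2Q\sum h_i\ge\sum J_i,$$
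where
$$J=2Qh+A+\mu\widehat X+(\gamma-6k)\chi+n\Big(k-\frac\gamma3(h-1)\Big).$$
The coefficient of $n$ exceeds $0.067$. Each junction arc satisfies
$$\mu\min(|x|,1)\le\mu l/\sqrt{2\pi}\le0.42\,l .$$
Since $A\ge\frac23P$, an annulus has $J\ge0.24P>3Q$, and the exceptional cell has $J\ge0$.

It remains to prove $J\ge3Q=39.610\ldots$ for a disc cell. Here $A=rP$, so (4) gives
$$A=rL+2\pi r^2,\qquad a=\pi r^2,\qquad L\ge2\pi r .$$
The last two terms of $J$ sum to at least $-0.336$. We also use the AM–GM inequality $2Q/r+qr^2\ge3(qQ^2)^{1/3}$. Put
$$\lambda=1+\varepsilon=\frac{L}{2\pi\mu r}\ge\frac1\mu .$$

**Case 1: $\lambda\ge2$.** Concave junction arcs are shorter than their inner parallels, so $\mu\widehat X\ge-0.42L$. Hence
$$A+\mu\widehat X\ge2\pi r^2+4\pi\mu r(r-0.42)\ge16.478r^2-2.561 ,$$
where we used $5.543r\le3r^2+2.561$. Thus $J\ge42.6-2.561-0.336>3Q$.

**Case 2: $\lambda\le2$ and some arc has $x\ge1$.** Let $X_-$ be the sum of $|x|$ over the concave arcs, so that $\widehat X\ge1-X_-$. Reflecting the concave arcs of $\Gamma$ in their chords gives $\pi r^2+2X_-\le L^2/4\pi$. Therefore
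$$rL-\mu X_-\ge rL-\frac\mu2\Big(\frac{L^2}{4\pi}-\pi r^2\Big)\ge2\pi r^2 .$$
The last inequality holds at $L=2\pi r$ and at $L=4\pi\mu r$, and in between by concavity. Thus
$$J\ge2Q/r+4\pi r^2+\mu-0.336\ge38.96+1.05-0.336>3Q .$$

**Case 3: $\lambda\le2$ and every arc has $x<1$.** Now $\widehat X\ge X$. By (6),
$$A+\mu\widehat X\ge(Q-\gamma+\pi\mu F)r^2,\qquad F=2\varepsilon+1/\lambda-\mu^2\lambda y .$$
Put $m=\min(n-6,4)$. Let $\Delta=0.131|m|$ if $m<0$, and $\Delta=-0.11m$ if $m\ge0$. We claim that $y$ can be chosen so that $\pi\mu F\ge\Delta$.

If $n\le2$, take $y=|\varepsilon|$. For $\varepsilon\ge0$, concavity gives $2\varepsilon-\mu^2\varepsilon(1+\varepsilon)\ge-0.21$, and $1/\lambda\ge1/2$. For $-0.05\le\varepsilon\le0$ we have $F\ge0.8$. So $F\ge0.29$, which suffices.

If $n\ge3$, use choice 2 of Lemma 6 with $\eta=\eta_{\max(n,4)}$. With $\zeta=1-\mu^2\eta=1-\eta/\eta_6$, we get
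$$F=\lambda\zeta+\varepsilon^2\Big[\frac1\lambda-\lambda\mu^2\frac{1-\eta}\eta\Big].$$

- For $n=3,4$ we have $\zeta=0.1339\ldots$ The bracket is nonnegative for $\lambda\le1.8$ and at least $-0.104$ otherwise. In both cases $F\ge\zeta/\mu$, so $\pi\mu F>0.42$.
- For $n=5$ the bracket is positive, so $\pi\mu F\ge\pi\zeta>0.145$.
- For $n\ge6$ the bracket is at least $1/4$, so $F\ge\zeta-\zeta^2$. Since $0\le-\zeta\le\min(0.028m,\,0.103)$, we get $\pi\mu F\ge-0.11m$.

This proves the claim.

Put $t=h-1$. Since $h\le3/2$,
$$r^2=1-2t+\frac{2h+1}{h^2}t^2\ge1-2t+\frac{16}9t^2.$$
Replacing $n$ by $m+6$ in $J$ can only decrease it. Hence
$$\begin{aligned}
J-3Q&\ge\Delta+km-\Big(2\Delta+\frac{\gamma m}3\Big)t+22t^2\\
&\ge0.01|m|-\frac{(0.155m)^2}{88}\ \ge\ 0,
\end{aligned}$$
because $|m|\le5$. This completes the proof of Proposition 3. ∎

## 7. Proofs of the theorems

### Theorem 1: the inequalities

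Consider a packing of the plane by bounded cells of arbitrary areas, periodic under a lattice $\mathcal L$ and with finitely many cells per period. Apply (W) on $\mathbb R^2/j\mathcal L$, divide by $j^2$, and let $j\to\infty$. Per period, this gives
$$\sum P_i+\Pi|V|\ge\sum\phi(A_i).\tag{14}$$

For a packing of $K$, place $j$ separated copies of it in a large torus, and add the complement of the copies of $K$ as one more cell. Apply (W), divide by $j$, and let $j\to\infty$. This gives
$$\sum P_i+P(K)+\Pi\Big(|K|-\sum A_i\Big)\ge\sum\phi(A_i).\tag{15}$$

If $\delta<1$, choose $\rho$ with $A_0=2\sqrt3\,\delta$ and rescale the cells to area $A_0$. The void area per cell is then $\gamma\rho^2$, and
$$e-\Pi\gamma\rho^2=P_0=\sqrt{A_0}\,\mathcal P(\delta).$$
So (15) and (14) are the inequalities in (a) and (b).

If $\delta=1$, the void term vanishes. Rescale to area $A_0$ for arbitrary $\rho$ and let $\rho\to0$. Then $e/\sqrt{A_0}\to\mathcal P(1)$.

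### Theorem 1: equality

Suppose equality holds in (b), with $\delta<1$. Project the rescaled packing to $T=\mathbb R^2/j\mathcal L$ with $j$ very large.

Any packing of $T$ whose cells lie in embedded round discs lifts to a periodic packing with the same perimeters. By (14), our packing minimizes $\sum\Phi$ among all such packings.

The comparisons in the proof of Lemma 4 are deletion, splitting, merging two neighbours, changes in a small ball, short flows, and sliding the contents of a hole. For large $j$ they all stay in this class. So the conclusions of Lemma 4 hold for the components of our cells, and all these components are discs.

By (8), equality holds in Lemma 7 for each component. In particular each has area $A_0$, so the cells are connected. All radii equal $\rho$, so all junction arcs are straight.

By (4), the inner curve of each cell is a convex polygon with at most six sides, length $4\sqrt3\,d$ and area $2\sqrt3\,d^2$. It is therefore a regular hexagon. Thus every cell is the rounded regular hexagon, and each of its six straight sides is shared in full with a neighbour. The packing is the wet honeycomb. ∎

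### Theorem 2

The regular hexagon of area $Q$, with corners rounded at radius 1, has area and perimeter both equal to $2\pi+2\pi\mu$. Packing $\Omega$ with scaled copies gives the upper bound $\sqrt Q$, as in [6].

For the lower bound, fix $\theta\in(0,1)$ and a finite union of closed squares $\Omega'\subset\Omega$ with $|\Omega\setminus\Omega'|\le\theta^2$. Take any packing of $N$ cells in $\Omega$ and dilate it by $R=\sqrt{NQ/|\Omega|}$. Let $E_i$ be the dilated cells and $h_i=P(E_i)/|E_i|$.

Discard the cells with $h_i>3/2$. Also discard the cells with $|E_i\setminus R\Omega'|>\theta$, of which there are at most $\theta R^2$. By the isoperimetric inequality, each remaining cell has area greater than 5.

By the coarea formula, we can intersect each remaining cell with $\{\operatorname{dist}(\cdot,R\Omega')<t_i\}$, for a suitable $t_i\in(0,1)$, while adding at most $\theta$ to its perimeter. Its ratio $P/A$ then increases by at most $\theta$.

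Place these cells in a square torus $T$ whose side is a large fixed multiple of $R$. Outside the 1-neighbourhood of $R\Omega'$, add
$$\frac{|T|-R^2|\Omega'|}Q-O(R)$$
of the rounded hexagons above, each of which has $3-2h=1$. Apply (C) and restore the discarded cells, noting that each contributes at most 3, and that those with $h_i>3/2$ contribute negatively. We obtain
$$\sum_{i=1}^N(3-2h_i)\le N+2\theta N+3\theta R^2+O(R),$$
where the implied constant depends only on $\Omega'$.

Let $N\to\infty$ and then $\theta\to0$. This gives $\sum h_i\ge N-o(N)$, uniformly over packings. Undoing the dilation,
$$H_N(\Omega)\ge(1-o(1))RN=(1-o(1))\sqrt Q\,N^{3/2}|\Omega|^{-1/2}.\qquad∎$$
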